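# Optimal small-depth lower bounds for small distance connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the smallest depth-$d$ circuit deciding whether two vertices of an $n$-vertex graph are at distance at most $k$ has size $n^{\Theta(k^{1/\lfloor d/2\rfloor})}$ whenever $d^d\le k\le n^{c/d}$. Both $c>0$ and the constants in the $\Theta$ are absolute, so $d$ may grow with $n$. The best previous lower bound, due to Chen, Oliveira, Servedio and Tan, was $n^{\Omega(k^{1/d}/d)}$. In our range we double the exponent of $k$ and also remove the factor $1/d$, matching the folklore upper bound.

The proof plants a path in a random graph that has decoys at about $d$ length scales. Decoys are shared between different parts of the graph, and an induction on depth shows that the relevant gates cannot detect the sharing.

## 1 Introduction

The problem $\mathit{STCONN}(k)$ asks whether two distinguished vertices $s,t$ of an undirected $n$-vertex graph, given by its adjacency matrix, are at distance at most $k$. We study the size of unbounded fan-in AND/OR/NOT circuits of depth $d$ for this problem. The standard circuits implement the recursion behind Savitch's theorem [Sav70], and the question is whether anything does better.

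### 1.1 Prior results

**Upper bounds (folklore).** Let $m=\lfloor d/2\rfloor$ and $r=\lceil k^{1/m}\rceil$. For $q\le r^j$, the statement that two vertices are at distance at most $q$ is an OR, over $r-1$ intermediate vertices, of an AND of $r$ such statements with bounds at most $r^{j-1}$. This gives circuits of depth $2m$ and size $n^{O(k^{1/m})}$.

**Lower bounds.** Ajtai [Ajt89] proved that $\mathit{STCONN}(k)\notin\mathsf{AC}^0$ for unbounded $k$. Explicit tradeoffs were given by Bellantoni, Pitassi and Urquhart [BPU92], by Beame, Impagliazzo and Pitassi [BIP98], and by Rossman [Ros14]. The closest work to ours is that of Chen, Oliveira, Servedio and Tan [COST16], who proved the bound $n^{\Omega(k^{1/d}/d)}$ for $k\le n^{1/5}$. Their exponent falls short of the upper bound in two ways: the power of $k$ is halved, and there is a factor $1/d$. They observe that their analysis is essentially tight for their hard function.

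Rossman [Ros24] later proved formula tradeoffs for very small $k$. His monotone bounds are tight, and his non-monotone bounds give circuit size $n^{\Omega(k^{1/(2d)})}$. Datta [Dat26] recently proved average-case bounds for products of permutations against polynomial-size constant-depth circuits.

### 1.2 Our results

| | Size at depth $d$ | Range |
|---|---|---|
| [BIP98] | $n^{k^{\exp(-O(d))}}$ | $k\le\log n$ |
| [Ros14] | $n^{\Omega((\log k)/d)}$ | $k\le\log\log n$ |
| [COST16] | $n^{\Omega(k^{1/d}/d)}$ | $k\le n^{1/5}$ |
| [Ros24] | $n^{\Omega(k^{1/(2d)})}$ | $k\le\log^* n$ |
| Folklore upper bound | $n^{O(k^{1/\lfloor d/2\rfloor})}$ | all $k$ |
| **This work** | $n^{\Omega(k^{1/\lfloor d/2\rfloor})}$ | $d^d\le k\le n^{c/d}$ |

**Theorem 1.** *There is an absolute constant $c>0$ such that the following holds for all $d,k\ge2$. Put $\tau=k^{1/\lfloor d/2\rfloor}$.*

*(a) If $d^d\le k\le n^{c/d}$, every depth-$d$ circuit for $\mathit{STCONN}(k)$ has size at least $n^{c\tau}$.*

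*(b) If $(k\log n)^{d^2}\le n^c$, every such circuit has size at least $n^{c\min\{\tau,\ \tau^{3/2}/d\}}$.*

The condition $d^d\le k$ says that $k^{1/d}/d\ge1$, so it holds whenever the bound of [COST16] is superpolynomial. For $k\le2^{\sqrt{\log n}}$ and large $n$, it also implies $k\le n^{c/d}$. At these distances, part (a) therefore determines the logarithm of the size up to an absolute constant factor, at every depth where [COST16] is nontrivial. For fixed $d$, it covers $k$ up to a power of $n$. It also shows that depth $2m+1$ is no better than depth $2m$, up to a polynomial.

One would like the same bound for all $k\le n^{\Omega(1)}$, with an exponent in this range independent of $d$, and also for $k<d^d$. We do not prove this. For $k$ much larger than $n^{c/d}$ we do not improve on [COST16], and for $k<d^d$ we have only part (b).

### 1.3 Our approach

Theorem 1 follows from a statement with explicit parameters.

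**Theorem 2.** *There is an absolute constant $C$ such that the following holds. Let $m\ge1$, $8\le D\le B$ and $K$ be integers, put $L=2m+2$, and suppose that*
$$D^2(DB)^m\le k,\qquad k^{C(1+m/D)}(\log n)^{CL}\le K,\qquad K^{D+6L}\le n^{1/4}.$$
*Then every circuit of depth at most $2m+1$ for $\mathit{STCONN}(k)$ has size greater than $K^{D^2B/64}$.*

Several ingredients of the proof come from earlier work. Recursive substitution of graphs for edges is used in [COST16]. Our black and white vertices come from the monotone lower bound of Karchmer and Wigderson [KW90]. Playing a planted subgraph against the low sensitivity of small-depth circuits follows Rossman [Ros08, Ros14]. Repeatedly repairing the first false input of a gate resembles the encoding arguments of Razborov (see [Bea95]) and of Paturi, Pudlák and Zane [PPZ99]. What is new is a way of sharing decoys that is justified by the lower bound itself at a smaller depth.

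## 2 Proof outline of Theorem 2

We plant a path $P$ in a random background graph. The main claim is that an AND gate $g$ that is true when all of $P$ is present is also true on a short part of $P$.

We grow such a part $Z$ in rounds. While $g$ is false, it has a false input $h$, which is an OR gate. Some input $g'$ of $h$ is true on all of $P$. By induction, a short addition to $Z$ makes $g'$ true, and hence makes $h$ true. We show that this addition could have been a typical part of the background. Small-depth circuits rarely notice such a change, so there are few rounds. The induction passes from $g$ directly to $g'$, which is why two layers of the circuit cost only one factor $\tau$ in length.

To avoid the factor $1/d$, a round that makes substantial progress must have probability $n^{-\Omega(1)}$. This needs $n^{\Omega(1)}$ decoy continuations of a known piece of $P$, at each of about $d$ scales. Private decoys would take $n^{\Omega(d)}$ vertices. We instead let each vertex branch only $K=n^{\Theta(1/d)}$ ways into a large shared pool, and accumulate the gain over $D=\Theta(d)$ steps.

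The price is that pool vertices have edges that planted vertices lack. To disguise a planted vertex we must add those edges and check that $g'$ stays true. Each of them is itself a long path, and the theorem at a smaller depth shows that $g'$ does not notice it.

### 2.1 Preliminaries

Logarithms are in base 2. Size counts all gates, including inputs, and depth counts the AND and OR gates on a path. We push negations to the inputs, merge adjacent gates of the same type, and add the complement of every gate. A circuit of size $S$ then has at most $2S$ gates, and AND and OR gates alternate.

We use the following consequence of Håstad's switching lemmas [Hås86, Hås14]. Write $\mathrm{DT}$ for decision tree depth.

**Theorem 3** ([Ros17]; it also follows from [HMS23]). *There is a constant $c_0\ge1$ with the following property. Let $F$ have a circuit of depth at most $L+1$ and size at most $\sigma\ge2$. Let $\rho$ leave each variable free independently with probability $\theta$ and fix the others uniformly. Then $\Pr[\mathrm{DT}(F{\restriction}\rho)\ge y]\le(\theta(c_0\log\sigma)^L)^y$ for every integer $y\geq 1$.*

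Let $\xi^Q$ denote $\xi$ with the bits in $Q$ flipped. Call $Q$ a *minimal sensitive set* of $F$ at $\xi$ if it is inclusion-minimal with $F(\xi^Q)\ne F(\xi)$.

**Lemma 4.** *Let $F$ be as in Theorem 3, on at most $n$ variables, and let $\theta=\frac12(c_0\log\sigma)^{-L}$. Let $X$ count the minimal sensitive sets of size $q$ at a uniform point $\xi$. For every integer $Y\ge1$,*
$$\mathbf E\big[(X-(Y/\theta)^q)_+\big]\le(n/\theta)^q\,2^{-Y}.$$

*Proof.* A function with a decision tree of depth at most $Y$ has at most $Y^q$ such sets at any point. Indeed, if $Q$ is one and $Q'\subsetneq Q$, then $Q\setminus Q'$ contains a variable queried on $\xi^{Q'}$. So $Q$ can be built by $q$ choices from lists of length $Y$.

Now put each variable in $J$ independently with probability $\theta$, and let $\rho$ fix the other variables as in $\xi$. Counting the sets inside $J$ gives $\theta^qX\le Y^q+n^q\Pr_J[\mathrm{DT}(F{\restriction}\rho)\ge Y]$. Apply Theorem 3. ∎

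We also use two standard facts.

- **Chernoff bound.** A Poisson variable, or a sum of independent bits, with mean at most $\mu$ exceeds $2\mu$ with probability at most $e^{-\mu/3}$.
- **Mecke equation** [LP17]. If $\eta$ consists of $\mathrm{Poisson}(\mu)$ independent copies of a random object and $o'$ is a further independent copy, then $\mathbf E\sum_{o\in\eta}f(o,\eta)=\mu\,\mathbf Ef(o',\eta+o')$ for every $f\ge0$.

## 3 Theorem 2 yields Theorem 1

*Proof of Theorem 1.* Let $m=\lfloor d/2\rfloor$. If $\tau<4096$, both bounds hold for small $c$, since the function depends on at least $n$ variables. Otherwise set
$$D=\min\{8m,\lfloor\sqrt\tau/8\rfloor\},\qquad B=\lfloor\tau/(64D)\rfloor,\qquad K=\lfloor n^{1/(128m)}\rfloor.$$
Then $8\le D\le B$. Since $D^2\le(8m)^2\le64^m$, we have $D^2(DB)^m\le k$. Since $D+6L\le32m$, we have $K^{D+6L}\le n^{1/4}$. Under either hypothesis, with $c$ small, $\log K\ge(\log n)/(128d)$.

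It remains to check the lower bound on $K$. In case (b) it follows directly from the hypothesis. In case (a) we have $\sqrt\tau\ge k^{1/d}\ge d$, so $D\ge m/8$. It then suffices that $d\log k$ and $d^2\log\log n$ are small fractions of $\log n$. The first is at most $c\log n$. If $d\ge(\log n)^{1/4}$, the second is at most $4d^2\log d\le4d\log k$. Otherwise it is at most $\sqrt{\log n}\,\log\log n$, and $\log n\ge1/c$.

Theorem 2 now gives size greater than $K^{D\tau/8192}=n^{\Omega(\tau D/m)}$. Finally, $D/m=\Omega(\min\{1,\sqrt\tau/d\})$, which is $\Omega(1)$ in case (a). ∎

## 4 The random expansion

From now on, fix parameters as in Theorem 2 and put $T=D^2B/8\ge64$. Fix a circuit of depth at most $L-1$ and size $S\le K^{T/8}$ on $n$-vertex graphs.

Let $u_j=B$ for odd $j\ge3$, and $u_j=D$ for all other $j\geq1$. Put $\Lambda_j=u_1\cdots u_j$, with $\Lambda_0=1$, and $\ell=\Lambda_L=D^2(DB)^m\le k$. For $j\ge1$,
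$$\Lambda_j\ge D\Lambda_{j-1},\qquad \Lambda_{j+2}=DB\,\Lambda_j.\tag{1}$$
Define
$$V_j=K^{D+6(L-j)},\quad M=K^4,\quad N_j=MV_j,\quad Y=\lceil5\ell(L+1)\log n\rceil,\quad R=2Y(2c_0T\log n)^L.$$
Since $8^L\le\ell$ and $T^L\le(DB)^{8m}\le\ell^8$, we have $R\le\ell^{O(1)}(\log n)^{L+1}$. So for a large enough $C$,
$$\sqrt K\ge24\,\ell^8R,\qquad K\ge\ell^{56m/D}.\tag{2}$$
In particular, $(4L+1)e^{-K/3}\le2^{-Y}$. Also $T\le\ell$, so there are at most $n^\ell$ gates.

A *position* is an integer in $[0,\ell]$. It has *level $j$* if $\Lambda_j$ divides it. A *$j$-span* is the interval between two consecutive positions of level $j$. A *$j$-graph* is a multigraph whose vertices sit at positions of level $j$ and whose edges each join the two ends of a $j$-span.

**Definition 5.** For $j\ge1$, the *expansion* of a $j$-graph $H$ is the random $(j-1)$-graph built as follows. All random choices are independent.

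1. Subdivide every edge into $u_j$ edges.
2. For each vertex $w$ of $H$, each $j$-span with an end at the position of $w$, and each $1\le r<u_j$, add $\mathrm{Poisson}(M)$ *hanging fragments*. These are paths of $r$ edges that start at the *root* $w$ and run into the span. For each pair of level-$(j-1)$ positions $p\le p'$ strictly inside one $j$-span, add $\mathrm{Poisson}(N_j)$ *floating fragments*. These are paths from $p$ to $p'$ on new vertices, and they may be single vertices.
3. At each level-$(j-1)$ position strictly inside a $j$-span, add $\mathrm{Poisson}(N_j)$ *black* and $\mathrm{Poisson}(N_j)$ *white* vertices. All other vertices are gray.
4. For each pair $w,w'$ at the left and right ends of a $(j-1)$-span such that $w$ is white or $w'$ is black, add the *random edge* $ww'$ with probability $K/N_j$.

Colors are ignored in later expansions. Fragments, black vertices and white vertices are called *atoms*.

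**Observation 6.** *Expansion creates no new left-to-right connection between vertices of $H$.*

Indeed, a left-to-right path from a gray vertex never enters a white vertex. If it enters a black vertex, it stays black and cannot reach the end of the span. Fragments are dead ends.

Write $|H|$ for the total number of vertices and edges of $H$.

**Lemma 7.** *Let $|H|\le V_j$. With probability at least $1-4e^{-K/3}$, the expansion $H'$ has at most $3\ell^3N_j$ vertices and satisfies $|H'|\le V_{j-1}/2$. This remains true if all Poisson means are doubled and at most $\ell$ further vertices and $\ell$ further edges are inserted before rule 4.*

*Proof.* With doubled means, the Chernoff bound gives at most $8\ell N_j$ hanging fragments, $2\ell^2N_j$ floating fragments, and $8\ell N_j$ black and white vertices. Before rule 4 there are then at most $3\ell^3N_j$ vertices and at most as many edges. Rule 4 adds at most $9\ell^6KN_j$ edges in expectation, and we apply the Chernoff bound once more. The total is at most $24\ell^6KN_j\le K^2N_j/2=V_{j-1}/2$. ∎

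**Dependence.** A hanging fragment *depends* on its root, and a random edge depends on its two ends. The new vertices and edges of a fragment depend on the fragment. Those produced by subdividing an edge depend on that edge. We extend dependence transitively, across successive expansions.

**Scenes.** The *skeleton* of a $j$-graph is the $0$-graph obtained from it by subdivision alone. A *scene of level $j$* is a $j$-graph $H$ with $|H|\le V_j$, together with a subgraph of its skeleton. The vertices and edges of the skeleton outside this subgraph are *erased*.

To *realize* a scene, expand $H$ down to a $0$-graph, and remove the erased objects and everything that depends on an erased vertex. Then name the vertices as follows.

- Reserve $\lfloor n/(2k)\rfloor$ vertices of the circuit's input graph for each position $0<p<\ell$. Send each vertex at $p$ to an independent uniform choice among these.
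- Send the vertices at position $0$ to $s$. Send those at position $\ell$ to a vertex $t'$, which is joined to $t$ by a fixed path of length $k-\ell$.

The image is an input to the circuit. Names may collide, which matters only at the very end of the proof.

**Observation 8.** *Condition on the expansions of a scene down to an $i$-graph $H'$ with $|H'|\le V_i$. The rest of the process is the realization of a level-$i$ scene on $H'$. Its erased objects are the objects of the skeleton of $H'$ that are to be removed.*

**Patterns.** A *marked scene* is a scene with a distinguished edge whose subdivision $P$, including both ends, is not erased. A *pattern* is a subgraph $U\subseteq P$ containing both ends, and $\|U\|$ is its number of edges. Let $O$ be the pattern consisting of the two ends alone. There are at most $4^\ell$ patterns. We identify a span under $P$ with the corresponding subpath of $P$.

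We use one run of the expansions and of the naming for all patterns. Let $x_U$ be the input obtained when $P\setminus U$ is erased as well. Let $\mathcal F_U$ be the $\sigma$-field recording the objects that are not removed, with their positions, colors, dependencies and names. Both $x_U$ and $\mathcal F_U$ increase with $U$. Given $\mathcal F_U$, the names of the vertices of $P\setminus U$, and the objects that depend on those vertices, are still to be generated by the rules above.

## 5 Plans and the flip lemma

Fix a marked scene of level $j$. In this section we describe pieces of $P$ as atoms, and show that adding them rarely changes a gate.

### 5.1 Plans

Let $f$ be an $i$-span of $P$ that is not contained in the pattern $U$. We define the *runs of $U$ in $f$*. If $i=0$, there are none. Otherwise, form the graph whose vertices are the level-$(i-1)$ vertices of $U$ in $f$, and whose edges are the $(i-1)$-spans of $f$ contained in $U$.

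No component of this graph contains both ends of $f$. So every component other than a bare end of $f$ has the form of a hanging or floating fragment. The runs are these components, together with the runs of $U$ in each $(i-1)$-span of $f$ not contained in $U$.

For $U\ne P$, let $\Pi_0(O,U)$ be the set of runs of $U$ in $P$.

Now let $1\le a\le j-2$. Call the $a$-spans of $P$ *blocks* and the $(a-1)$-spans *steps*. An *$a$-state* is a pattern $Z$ with two properties:

- Each component of $Z$ has its ends at positions of level $a-1$ and contains a position of level $a$.
- In each block, $Z$ contains either all of the edges or at most half of them.

Thus $Z$ meets an incomplete block in at most a prefix and a suffix.

Call a pattern $U\supseteq Z$ *admissible* if $\|U\|-\|Z\|\le\Lambda_a/4$. In that case every block that is incomplete in $Z$ has a step not contained in $U$. Call the first such step the *cut* of the block. The set $\Pi_a(Z,U)$ has three kinds of members.

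- **Junctions.** These are the vertices of $U\setminus Z$ at positions of level $a$. A junction whose largest level is $i$ has the form of a one-vertex floating fragment in the expansion of an $(i+1)$-graph.
- **Disguised vertices.** These are the other vertices of $U\setminus Z$ at positions of level $a-1$. Each is given the color black if it lies to the left of the cut of its block, and white otherwise.
- **Runs.** These are the runs of $U$ in the steps not contained in $U$.

The steps contained in $U$ but not in $Z$ are called *forced*. A forced step to the left of the cut has a black right end, and one to the right of the cut has a white left end. We *assign* the step to that end. In particular, the ends of a forced step form a pair to which rule 4 applies.

An *$a$-plan over $Z$* is a nonempty subset $A$ of some $\Pi_a(Z,U)$ in which the root of every hanging run lies in $Z$ or in another member of $A$. It keeps the colors of its members, and the forced steps that have both ends in $Z$ or in members of $A$. A *$0$-plan over $O$* is defined in the same way from the sets $\Pi_0(O,U)$. Write $Z+A$ for the pattern formed by $Z$, the members of $A$ and its forced steps.

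Each member has a vertex of its own, so $|A|\le\ell$. A member is described by its level, its end positions and, for a disguised vertex, its color and whether a forced step is assigned to it. So for given $a$ and $Z$,
$$\text{there are at most }\ell^{4q}\text{ plans with }q\text{ members.}\tag{3}$$

**Intensity and cost.** Let $\lambda(A)$ be the product of the Poisson means of the atom types that correspond to the members of $A$, times $K/N_a$ for each forced step.

Call a member *free* if it is a junction, a floating run, or a disguised vertex with no forced step assigned to it. A free member contributes at least $K^D$ to $\lambda(A)$. A hanging run contributes $M$. A disguised vertex together with its forced step contributes $K$. Let $\mathrm{cost}(A)$ count $D$ for each free member and $1$ for each other member. Then
$$K^{\mathrm{cost}(A)}\le\lambda(A)\le n^\ell,\qquad\text{and}\quad\lambda(A)\ge M^{|A|}\ \text{ for a $0$-plan.}\tag{4}$$

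**Performing a plan.** Start from the objects recorded in $\mathcal F_{Z+A}$, and give the disguised vertices their colors. In the expansion of the $a$-graph, rule 4 now applies to some pairs of present vertices to which it did not apply before. For each such pair, other than the ends of a forced step, add an edge with probability $K/N_a$. Call these the *extra edges*. Expand them and name their vertices using fresh randomness, and call the resulting input $x_{Z,A}$. A $0$-plan has no extra edges.

For $A'\subseteq A$, regard the members of $A$ as atoms, and the forced steps and extra edges as random edges. Obtain $x_{Z,A'}$ by deleting the members outside $A'$ and everything that depends on them. If $A'$ is a plan, this has the same law given $\mathcal F_P$ as performing $A'$ directly.

We say that $A$ is a *minimal flip* for a gate $h$ if $h(x_{Z,A})\ne h(x_Z)$, while $h(x_{Z,A'})=h(x_Z)$ for all $A'\subsetneq A$.

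**Observation 9.** *Given $\mathcal F_Z$, performing $A$ has the same law as the following process. Insert new atoms of the types and at the places listed in $A$. Insert a random edge for each forced step. Generate everything else that depends on the new atoms by Definition 5.*

Indeed, runs and junctions are gray, as fragments are, and the later rules treat them in the same way. A disguised vertex differs from an atom of its new color only in the coins of rule 4 that it missed while gray. The extra edges supply exactly those coins. Later expansions ignore colors.

### 5.2 The flip lemma

**Lemma 10.** *Let $A$ be a plan over $Z$ with $q$ members, and let $h$ be a gate. With probability at least $1-n^{4\ell}2^{-Y}$,*
$$\Pr[A\text{ is a minimal flip for }h\mid\mathcal F_Z]\le 2R^q/\lambda(A).\tag{5}$$

*Proof.* We generate the realization for $Z$ in another way. Run the expansions with all Poisson means doubled, and let $\Omega$ be the named outcome. Write $|\Omega|$ for the size of its $0$-graph. Give each atom an independent fair bit, and let $\xi$ be the vector of these bits. Call the atoms with bit $0$ *inactive*, and delete them together with everything that depends on them. Then carry out the erasures for $Z$.

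By Poisson thinning, what remains is distributed as the ordinary realization, and we take it to be the one recorded in $\mathcal F_Z$. Given $\mathcal F_Z$, the inactive atoms form independent Poisson families with the original means. The objects that depend on them are still to be generated.

Fix $\Omega$ with $|\Omega|\le n$. Each input variable of the circuit is a constant or an OR of ANDs of bits of $\xi$. So the value $F(\xi)$ of $h$ has a circuit of depth at most $L+1$ and size at most $2S+2n^2\le n^{2T}$, on at most $n$ bits. Let $X$ be the number of minimal sensitive sets of size $q$ of $F$ at $\xi$, and put $X=0$ if $|\Omega|>n$. Lemma 4 gives
$$\mathbf E[(X-R^q)_+]\le n^{2\ell}2^{-Y}.$$

A *copy* of $A$ is a set of inactive atoms with the types, places and roots listed in $A$, in which the ends of each forced step are joined by a random edge. The members of $A$ have distinct types or places, so a set of atoms is a copy in at most one way.

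Apply the Mecke equation to the members in turn, taking the member that contains a root before the run hanging from it. Each forced step is present with probability $K/N_a$. By Observation 9, counting only the minimal sensitive sets that are copies of $A$ gives
$$\mathbf E[X\mid\mathcal F_Z]\ \ge\ \lambda(A)\Pr\big[A\text{ is a minimal flip for }h\text{ and }|\Omega^A|\le n\ \big|\ \mathcal F_Z\big].$$
Here $\Omega^A$ is the doubled process with the atoms and forced steps of $A$ inserted.

The left side of (5) is therefore at most $R^q/\lambda(A)+\varepsilon$, where
$$\varepsilon=\mathbf E[(X-R^q)_+\mid\mathcal F_Z]+\Pr[|\Omega^A|>n\mid\mathcal F_Z].$$
By Lemma 7, $\mathbf E\varepsilon\le2n^{2\ell}2^{-Y}$. Markov's inequality and (4) show that $\varepsilon\le1/\lambda(A)$ except with probability at most $2n^{3\ell}2^{-Y}$. ∎

## 6 Proof of Theorem 2

We show that a gate of depth $b$ does not notice an edge of level $b+1$. Put $\beta_b=n^{5\ell(b+1)}2^{-Y}$.

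**Proposition 11.** *Let $1\le b\le L-1$. For every marked scene of level $b+1$ and every gate $g$ of depth at most $b$, with probability at least $1-\beta_b$,*
$$\Pr[g(x_O)\ne g(x_P)\mid\mathcal F_O]\le K^{-3}.$$

*Proof of Theorem 2.* Apply the proposition with $b=L-1$ to the output gate and to the scene consisting of one marked edge. We have $\beta_{L-1}\le n^{-5\ell}$. By Lemma 7, with probability at least $1-2^{-Y}$ there are at most $n^{1/4}$ vertices. Since $k\le n^{1/4}$, their names then collide with probability at most $1/4$.

So in some outcome all names are distinct and the circuit takes the same value on $x_O$ and $x_P$. The graph $x_P$ has an $s$–$t$ path of length $k$. Such a path in $x_O$, or a shorter one, would have to go from $s$ to $t'$ strictly left to right, which Observation 6 rules out. Hence the circuit does not compute $\mathit{STCONN}(k)$. ∎

We prove Proposition 11 by induction on $b$. Fix a marked scene of level $b+1$, and assume the proposition for all smaller positive depths.

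### 6.1 Extra edges go unnoticed

**Lemma 12.** *Let $3\le a\le b-1$, let $Z$ be an $a$-state, and let $U\neq Z$ be admissible. Put $\Pi=\Pi_a(Z,U)$, and let $g'$ be a gate of depth at most $a-2$. With probability at least $1-n\beta_{a-2}$,*
$$\Pr[g'(x_{Z,\Pi})\ne g'(x_U)\mid\mathcal F_P]\le1/2.\tag{6}$$

*Proof.* Since $Z+\Pi=U$, the input $x_{Z,\Pi}$ is $x_U$ with the extra edges added. These are generated from the objects in $\mathcal F_U$ using fresh randomness, so we may condition on $\mathcal F_U$ in place of $\mathcal F_P$.

Let $H'$ be the $(a-1)$-graph of the expansion, and let $e_1,\dots,e_r$ be the extra edges. Call the outcome *oversized* if $|H'|>V_{a-1}/2$ or $r>K^2$. When $H'$ has at most $3\ell^3N_a$ vertices, the mean of $r$ is at most $3\ell^4K\le K^2/2$. By Lemma 7 and the Chernoff bound, the outcome is oversized with probability at most $2^{-Y}$.

Condition on the expansions down to $H'$ and on $e_1,\dots,e_r$, and suppose the outcome is not oversized. Let $y_i$ be $x_U$ with the first $i$ extra edges added. By Observation 8, $(y_{i-1},y_i)$ is the pair $(x_O,x_P)$ of a level-$(a-1)$ scene on $H'+e_1+\dots+e_i$, with $e_i$ marked.

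Apply Proposition 11 at depth $a-2$. Given also the objects of $y_{i-1}$, we have $g'(y_{i-1})\ne g'(y_i)$ with conditional probability at most $K^{-3}$, outside an event $\mathcal B_i$ of probability at most $\beta_{a-2}$. The data on which we have conditioned determine $\mathcal F_U$. Summing over $i\le K^2$, the left side of (6) is at most
$$K^{-1}+\Pr[\text{oversized or some }\mathcal B_i\mid\mathcal F_U].$$
The second term has mean at most $(K^2+1)\beta_{a-2}$. By Markov's inequality it is at most $1/4$, except with probability at most $n\beta_{a-2}$. ∎

Let $\mathcal E$ be the event that some instance of (5) or (6) fails for the fixed scene. There are at most $n^{4\ell}$ instances, so
$$\Pr[\mathcal E]\le n^{4\ell+1}\beta_{b-1}.\tag{7}$$

### 6.2 Histories

For an $a$-plan $A$ over an $a$-state $Z$, define $Z\oplus A$ in three stages, starting from $Z+A$. First add every step that contains a run of $A$. Then add every block whose interior contains a free member of $A$. Finally, add every block more than half of whose edges are present.

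Let $Z_0$ be an $a$-state in which each block is complete or has no edges. An *$a$-history* from $Z_0$ is a sequence $A_1,\dots,A_r$, where $A_i$ is an $a$-plan over $Z_{i-1}$ and $Z_i=Z_{i-1}\oplus A_i$. Its cost is $\sum_i\mathrm{cost}(A_i)$.

**Lemma 13.** *Every $Z_i$ is an $a$-state. If the history has cost at most $T$, then $\|Z_r\|-\|Z_0\|\le\Lambda_{a+2}/4$, and at most $T/D$ components of $Z_r$ are disjoint from $Z_0$.*

*Proof.* Consider a plan $A_i$ and a block with no free member of $A_i$ in its interior. Each black member in the block has a forced step on its left. So the black members form a chain that extends a prefix in $Z_{i-1}$, or that starts at a junction in $A_i$. The white members form a chain on the right in the same way.

Forced steps contain no runs, and all runs of $A_i$ in this block are hanging. So each run lies in the step immediately beyond the prefix or the suffix, as extended by these chains. Hence, before the last stage, the block gains only a longer prefix and suffix, and at most one step per member. This shows that $Z_i$ is an $a$-state. It also shows that each component of $Z_i$ disjoint from $Z_{i-1}$ contains a free member, which gives the bound on components.

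Charge $\Lambda_a$ edges to each free member. A block that never contains a free member in its interior ends with at most twice the number of edges that it gained step by step. So we may charge $2\Lambda_{a-1}$ edges to each other member. By (1), the total is at most $2T\Lambda_a/D=\Lambda_{a+2}/4$. ∎

We use the positive values $a=b-1,b-3,\dots$, of which there are at most $m$. Put $\mathcal Z_{b-1}=\{O\}$. For $a\ge3$, let $\mathcal Z_{a-2}$ be the set of final states of the $a$-histories of cost at most $T$ that start in $\mathcal Z_a$, including the empty ones. An $a$-state is also an $(a-2)$-state in which each block is complete or has no edges, so it is a valid starting state.

**Lemma 14.** *$|\mathcal Z_a|\le K^{T/8}$.*

*Proof.* By Lemma 13, all these states have at most $\kappa=2+mT/D$ components. Given the starting state of a history, we can describe its final state by two pieces of data:

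- at most $T/D$ new intervals, for which there are at most $\ell^{2T/D}$ choices;
- for each of at most $2\kappa$ old endpoints, the number of steps by which it moves, for which there are at most $\Lambda_{a+2}/\Lambda_{a-1}\le(DB)^2$ choices each.

Since $(DB)^m\le\ell$ and $T/D\ge8$,
$$|\mathcal Z_a|\le\big(\ell^{2T/D}(DB)^{4\kappa}\big)^m\le\ell^{6mT/D+8}\le\ell^{7mT/D}.$$
Now use (2). ∎

Let $g$ be an AND gate. We say that a history *occurs for $g$* if the following hold for every $i$.

1. We have $g(x_{Z_{i-1}})=0$. Let $h_i$ be the first input of $g$ that is false on $x_{Z_{i-1}}$.
2. Inequality (5) holds for $Z_{i-1}$, $A_i$ and $h_i$.
3. $\Pr[A_i\text{ is a minimal flip for }h_i\mid\mathcal F_P]\ge(4\ell^4)^{-|A_i|}$.

**Lemma 15.** *For each $a$, $Z_0$ and $g$, the conditional probability given $\mathcal F_O$ that some $a$-history from $Z_0$ of cost greater than $T$ occurs for $g$ is at most $K^{-T/2}$.*

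*Proof.* Fix a history. Conditions 1 and 2 for index $i$ are determined by $\mathcal F_{Z_{i-1}}$. Condition 3 is determined by $\mathcal F_{Z_i}$, because $Z_{i-1}+A_i\subseteq Z_i$. By Markov's inequality, (4) and (5), the three conditions hold with conditional probability at most
$$(8\ell^4R)^{|A_i|}K^{-\mathrm{cost}(A_i)}\le K^{-\mathrm{cost}(A_i)/2}\big(8\ell^4R/\sqrt K\big)^{|A_i|}$$
given $\mathcal F_{Z_{i-1}}$. By (2) and (3), the sum of $(8\ell^4R/\sqrt K)^{|A|}$ over all $a$-plans over a given state is at most $\sum_{q\ge1}3^{-q}=1/2$. Multiplying along each history and summing gives at most $K^{-T/2}\sum_{r\ge1}2^{-r}=K^{-T/2}$. ∎

Let $\mathcal H$ be the event that a history of cost greater than $T$ occurs for some $a$ in our list, some $Z_0\in\mathcal Z_a$ and some AND gate. By Lemmas 14 and 15,
$$\Pr[\mathcal H\mid\mathcal F_O]\le m\cdot K^{T/8}\cdot2S\cdot K^{-T/2}\le K^{-3}/3.\tag{8}$$

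### 6.3 Completing the proof

We first note a fact about literals.

$(*)$ *Suppose that a literal is false on $x_Z$ and true on $x_P$. Then it is positive, and it is true on $x_U$ for some $U\supseteq Z$ with $\|U\|\le\|Z\|+1$.*

Indeed, once all vertices of $P$ are present, the only missing edges are those of $P$ itself.

**Lemma 16.** *Suppose that neither $\mathcal E$ nor $\mathcal H$ holds. Let $a$ be in our list, let $Z_0\in\mathcal Z_a$, and let $g$ be an AND gate of depth at most $a$ with $g(x_P)=1$. Then $g(x_Z)=1$ for some pattern $Z\supseteq Z_0$ with $\|Z\|-\|Z_0\|\le\Lambda_{a+2}/4$.*

*Proof.* We use induction on $a$. Histories from $Z_0$ that occur for $g$ have cost at most $T$. Take a longest one, possibly empty, and let $Z$ be its final state. By Lemma 13, it suffices to show that $g(x_Z)=1$.

Suppose not, and let $h$ be the first input of $g$ that is false on $x_Z$. Then $h(x_P)=1$. If $h$ is a literal, let $g'=h$. Otherwise let $g'$ be an input of the OR gate $h$ that is true on $x_P$. In both cases $g'(x_Z)=0$. We find an admissible $U$ such that, with $\Pi=\Pi_a(Z,U)$,
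$$\Pr[g'(x_{Z,\Pi})=1\mid\mathcal F_P]\ge1/2.$$

- If $g'$ is a literal, take $U$ from $(*)$. Extra edges cannot falsify a positive literal.
- Otherwise $a\ge3$, and $g'$ is an AND gate of depth at most $a-2$. Since $Z\in\mathcal Z_{a-2}$, the induction hypothesis gives an admissible $U$ with $g'(x_U)=1$. Now apply (6).

Whenever $g'(x_{Z,\Pi})=1$, we have $h(x_{Z,\Pi})\ne h(x_Z)$. So some inclusion-minimal $A\subseteq\Pi$ changes the value of $h$. By minimality, $A$ has no hanging run whose root is missing, so $A$ is a plan. Summing over the $a$-plans over $Z$,
$$\sum_A\Pr[A\text{ is a minimal flip for }h\mid\mathcal F_P]\ \ge\ \frac12\ >\ \frac13\ \ge\ \sum_A(4\ell^4)^{-|A|},$$
where the last inequality is by (3). Hence some plan satisfies condition 3. It satisfies condition 2 because $\mathcal E$ does not hold. Appending it gives a longer history that occurs for $g$, a contradiction. ∎

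*Proof of Proposition 11.* By (7) and Markov's inequality, with probability at least $1-\beta_b$ we have
$$\Pr[\mathcal E\mid\mathcal F_O]\le K^{-3}/3.$$
Fix such an outcome of $\mathcal F_O$. All instances of (5) with $Z=O$ then hold, because they are determined by $\mathcal F_O$.

Replacing $g$ by its complement if necessary, assume that $g(x_O)=0$. If $g$ is an AND gate, let $h$ be its first input that is false on $x_O$. Otherwise let $h=g$. So $h$ is an OR gate or a literal, it is determined by $\mathcal F_O$, and $h(x_O)=0$.

Suppose that $g(x_P)=1$ and that neither $\mathcal E$ nor $\mathcal H$ holds. Then $h(x_P)=1$. So either $h$ is a literal, or it has an input true on $x_P$ that is a literal or an AND gate of depth at most $b-1$. By $(*)$, or by Lemma 16 with $a=b-1$, there is a pattern $U$ with $\|U\|\le\Lambda_{b+1}/4$ and $h(x_U)=1$. In particular $U\ne P$, so some $0$-plan $A\subseteq\Pi_0(O,U)$ is a minimal flip for $h$.

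By (2)–(5), the conditional probability that such a $0$-plan exists is at most
$$\sum_{q\ge1}\ell^{4q}\cdot2(R/M)^q\le K^{-3}/3.$$
Adding the bounds for $\mathcal E$ and $\mathcal H$ gives $\Pr[g(x_O)\ne g(x_P)\mid\mathcal F_O]\le K^{-3}$. ∎

## References

[Ajt89] M. Ajtai. First-order definability on finite structures. *Ann. Pure Appl. Logic* 45, 1989.

[Bea95] P. Beame. A switching lemma primer. Technical report, University of Washington, 1995.

[BIP98] P. Beame, R. Impagliazzo, T. Pitassi. Improved depth lower bounds for small distance connectivity. *Comput. Complexity* 7, 1998.

[BPU92] S. Bellantoni, T. Pitassi, A. Urquhart. Approximation and small-depth Frege proofs. *SIAM J. Comput.* 21, 1992.

[COST16] X. Chen, I. C. Oliveira, R. A. Servedio, L.-Y. Tan. Near-optimal small-depth lower bounds for small distance connectivity. STOC 2016. arXiv:1509.07476.

[Dat26] A. Datta. Public-key cryptography in AC⁰ against AC⁰ from circuit lower bounds. arXiv:2612.38071, 2026.

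[Hås86] J. Håstad. *Computational Limitations for Small Depth Circuits.* MIT Press, 1986.

[Hås14] J. Håstad. On the correlation of parity and small-depth circuits. *SIAM J. Comput.* 43, 2014.

[HMS23] P. Harsha, T. Molli, A. Shankar. Criticality of AC⁰-formulae. CCC 2023.

[KW90] M. Karchmer, A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. *SIAM J. Discrete Math.* 3, 1990.

[LP17] G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.

[PPZ99] R. Paturi, P. Pudlák, F. Zane. Satisfiability coding lemma. *Chicago J. Theoret. Comput. Sci.*, 1999.

[Ros08] B. Rossman. On the constant-depth complexity of $k$-clique. STOC 2008.

[Ros14] B. Rossman. Formulas vs. circuits for small distance connectivity. STOC 2014.

[Ros17] B. Rossman. An entropy proof of the switching lemma and tight bounds on the decision-tree size of AC⁰. Manuscript, 2017.

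[Ros24] B. Rossman. Formula size-depth tradeoffs for iterated sub-permutation matrix multiplication. arXiv:2406.16015, 2024.

[Sav70] W. Savitch. Relationships between nondeterministic and deterministic tape complexities. *J. Comput. System Sci.* 4, 1970.
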